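\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathcal{T}}
\newcommand{\Tdk}{\T_{d,k}}
\newcommand{\dT}{\partial\T}
\newcommand{\F}{\mathcal{F}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\AAut}{AAut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}

\title{Quasi-isometry and Measure Equivalence\\ of Almost Automorphism Groups of Trees}
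\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Neretin's group of almost automorphisms of the $(d+1)$-regular tree is quasi-isometric to the Higman--Thompson group $V_{d,k}$, for all $d\geq 2$ and $k\geq 1$. This settles the question, raised by Le Boudec, whether Neretin's group is quasi-isometric to a finitely generated group. We also prove that all Neretin groups and all Higman--Thompson groups are measure equivalent to Thompson's group $V$. So although Neretin's group has no lattices, neither quasi-isometry nor measure equivalence distinguishes it from a discrete group.
\end{abstract}

\section{Introduction}

When does a locally compact group look like a discrete one? The classical reason is the presence of a lattice. A compactly generated group is quasi-isometric to its cocompact lattices and measure equivalent to all its lattices, and many results pass between discrete and non-discrete groups in this way. If there are no lattices, one can still ask for a discrete group with the same large-scale geometry, or with the same ergodic theory.

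This article answers both questions for the best known simple groups without lattices. Let $\Tdk$ be the rooted tree in which the root has $k\geq1$ children and every other vertex has $d\geq 2$ children. Its almost automorphism group $\AAut(\Tdk)$ is called a Neretin group, after Neretin \cite{n92}, who introduced it for the regular tree $\T_{d,d+1}$. Neretin's group is simple \cite{k99}. Bader, Caprace, Gelander and Mozes \cite{bcgm12} proved that it has no lattices, and Zheng \cite{zhe19} that it has no non-trivial invariant random subgroups. When Le Boudec showed that it is compactly presented, he pointed out that it was unknown whether it is quasi-isometric to any finitely generated group \cite[Section 1]{lb17}.

The discrete group most closely related to $\AAut(\Tdk)$ is the Higman--Thompson group $V_{d,k}$. It is a dense subgroup, so the inclusion is very far from a quasi-isometry. Nevertheless, several theorems about it have been carried over, each by its own argument. Le Boudec \cite{lb17} bounded the Dehn function of $\AAut(\Tdk)$ from above by that of $V_{d,k}$. Sauer and Thumann \cite{st17} extended Brown's theorem \cite{b87} that $V_{d,k}$ is of type $F_\infty$. Goffer and Lederle \cite{gl19} showed that hyperbolic almost automorphisms are classified up to conjugacy by the strand diagrams used for $V_{d,k}$, once the rotation system, that is, the order of the edges at each vertex, is forgotten. Our starting point is to ask what else is lost by forgetting these orders.

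On the large scale, nothing is. We prove that \emph{$\AAut(\Tdk)$ is quasi-isometric to $V_{d,k'}$ for all $d\geq2$ and $k,k'\geq1$}, see Theorem \ref{thm:qi}. In particular the Neretin group of the trivalent tree is quasi-isometric to Thompson's group $V=V_{2,1}$. The theorem holds for all groups of almost automorphisms whose local action lies in a closed self-similar group $G$ of finite index in $G\wr\Sym(d)$. This covers the groups of Caprace and De Medts \cite{cdm11}, and the simple group that Barnea, Ershov and Weigel \cite{bew11} built from the Grigorchuk group. It also shows that for fixed $d$ the groups $V_{d,k}$ are all quasi-isometric, whereas their isomorphism classes correspond to the values of $\gcd(k,d-1)$ \cite{h74,p11}.

For measure equivalence we obtain a complete classification: \emph{all the groups $\AAut(\Tdk)$ and $V_{d,k}$ are measure equivalent to $V$}, see Theorem \ref{thm:me}.

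Both proofs use the operations of splitting a tree into $d$ subtrees and merging $d$ trees into one. They are the edges of a graph that goes back to Brown \cite{b87} and Stein \cite{s92}; see \cite{st17,glu21} for Neretin groups. For fixed $d$ and $k$, this graph depends only on the number $M$ of ways to merge $d$ given trees, which is $1$ for Neretin groups and $d!$ for Higman--Thompson groups. We first multiply $M$ by $2^{d-1}$, by storing bits in the order in which subtrees hang from a ray. This is reminiscent of the way Genevois and Tessera \cite{gt21} move lamps in lamplighter groups. Then we replace $M$ by $M+1$, by redistributing the merges along a bounded flow with constant divergence. Such flows were used by Block and Weinberger \cite{bw92} and Whyte \cite{w99}. Here the difficulty is that the redistribution changes the graph that carries the flow. We deal with it by using merges of two colours, each of which is moved only with the help of the other. For measure equivalence we treat the splitting rules as a presentation with a measure space of generators and apply Tietze transformations, in the spirit of the edge slidings of Gaboriau \cite{g00} and Hjorth \cite{hj06}.

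Our quasi-isometries do not change $d$, and we leave the following open.

\begin{question}
Can $\AAut(\T_{d,k})$ and $\AAut(\T_{d',k'})$ be quasi-isometric if $d\neq d'$?
\end{question}

\section{Preliminaries}

\subsection{Almost automorphisms with prescribed local action}

Fix $d\geq2$. We write $\T=\Tdk$ and $\T_d=\T_{d,d}$, and we order the children of every vertex from left to right. A \emph{ball} $B$ is the set of boundary points below a vertex other than the root, and its \emph{depth} is the distance of that vertex from the root. Let $J_B\colon\dT_d\to B$ be the order preserving identification. For the balls of depth one in $\dT_d$ we denote these maps by $J_1,\dots,J_d$. If a clopen set is partitioned into balls, then the number of parts modulo $d-1$ does not depend on the partition \cite[Lemma 2.4]{gl19}.

For a subgroup $G\leq\Aut(\T_d)$ let $\widehat G\cong G\wr\Sym(d)$ be the group of all $g\in\Aut(\T_d)$ such that for every $i$ there is a $j$ with $gJ_i\in J_jG$.

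\begin{definition}
We call $G$ \emph{admissible} if it is closed and a finite index subgroup of $\widehat G$. We put $M(G):=[\widehat G:G]$. A \emph{$G$-chart} is an injective map $f\colon\dT_d\to\dT$ such that $\dT_d$ is a finite union of balls $B$ with $fJ_B\in J_{B'}G$ for some ball $B'$. The group $\AAut_G(\T)$ consists of the bijections $g$ of $\dT$ such that $gJ_B$ is a $G$-chart for every ball $B$.
\end{definition}

Since $G$ and $G^d$ are both open in $\widehat G$, there is a unique group topology on $\AAut_G(\T)$ in which $G^k$, acting on the balls of depth one, is a compact open subgroup; compare \cite[Sections 4 and 7]{lb17}.

\begin{example}\label{ex:groups}
The group $G=\Aut(\T_d)$ gives $\AAut(\Tdk)$ and has $M(G)=1$. The trivial group gives $V_{d,k}$ and has $M(G)=d!$. The infinitely iterated wreath product of a subgroup of $\Sym(d)$ is admissible and gives the groups of \cite{cdm11}. The closure of a self-similar regular branch group is admissible as well. For the first Grigorchuk group one obtains the group of \cite{bew11}, see \cite{lb17}.
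\end{example}

We use the following facts from \cite[Chapters 3 and 4]{ch16}. A left-invariant pseudo-metric with compact open balls on a locally compact group is unique up to coarse equivalence. Compact generation is invariant under coarse equivalence, and a coarse equivalence between compactly generated groups is a quasi-isometry for their word metrics.

\subsection{Caret systems}

Let $Z$ be a disjoint union of finitely or countably many copies of $\dT_d$. Its balls are these copies and the balls inside them. The main example is $Z=\dT$.

\begin{definition}\label{def:system}
A \emph{caret system} over $Z$ is a set $P$ of \emph{pieces} with the following structure.
\begin{enumerate}
\item Every piece $t$ has a \emph{support}, which is a non-empty compact open subset of $Z$. It also has a set $\pi(t)\subset P$ of $d$ \emph{children}, whose supports partition that of $t$.
\item For every ball $B$ there is a \emph{standard} piece $[B]$ with support $B$. Its children are the standard pieces of the maximal proper subballs of $B$.
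\end{enumerate}
A \emph{forest} is a finite set of pieces with disjoint supports. Replacing one of its pieces by the children of that piece is a \emph{split}, the inverse operation is a \emph{merge}, and the result of finitely many splits is a \emph{refinement}. We require:
\begin{enumerate}\setcounter{enumi}{2}
\item Every forest has a refinement consisting of standard pieces.
\end{enumerate}
A \emph{$d$-forest} is a forest $\sigma$ with $d$ pieces, and its \emph{parents} are the pieces $t$ with $\pi(t)=\sigma$. The system is \emph{$M$-regular} if every $d$-forest has exactly $M$ parents.
\end{definition}

\begin{remark}\label{rem:confluence}
Two different splits of a forest commute. Hence two forests joined by $r$ splits and merges have a common refinement, which is reached from each of them by at most $r$ splits. This does not use the third axiom.
\end{remark}

We count a piece among its own descendants. The \emph{complexity} $\|t\|$ is the number of non-standard descendants of $t$, and the complexity of a forest is the sum of the complexities of its pieces. These numbers are finite by the third axiom.

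\begin{lemma}\label{lem:unique}
For every $M\geq 1$ there is an $M$-regular caret system over $Z$, and it is unique up to isomorphism.
\end{lemma}

\begin{proof}
The pieces of complexity $0$ are the standard ones. The pieces of complexity $n+1$ are the non-standard parents of the $d$-forests $\sigma$ of complexity $n$. Their number must be $M-1$ if $\sigma=\pi([B])$ for a ball $B$, and $M$ otherwise. Both claims follow by induction.
\end{proof}

The \emph{Stein graph} of a caret system over $\dT$ has as vertices the forests whose supports cover $\dT$, and an edge for every split. It is connected by the third axiom.

\begin{definition}
We denote by $\Sigma(k,M)$ the set of vertices with exactly $k$ pieces in the Stein graph of the $M$-regular caret system over $\partial\Tdk$. We equip it with the restriction of the graph metric.
\end{definition}

\begin{lemma}\label{lem:model}
If $G$ is admissible, then $\AAut_G(\Tdk)$ is coarsely equivalent to $\Sigma(k,M(G))$.
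\end{lemma}

\begin{proof}
Take as pieces the cosets $fG$ of $G$-charts. Let the support of $fG$ be the image of $f$, and put $\pi(fG):=\{fJ_1G,\dots,fJ_dG\}$ and $[B]:=J_BG$. This is well defined because $G\leq\widehat G$, and it is a caret system by the definition of a chart. Given a $d$-forest $\{f_1G,\dots,f_dG\}$, let $f$ be the chart with $fJ_i=f_i$ for all $i$. The parents of this forest are the cosets contained in $f\widehat G$. So the system is $M(G)$-regular.

The group acts on the Stein graph by composition from the left. It is transitive on the vertices with $k$ pieces. The stabilizer of the standard forest of depth one is the compact open subgroup $G\wr\Sym(k)$. As the graph is locally finite, the orbit map pulls its metric back to a left-invariant pseudo-metric with compact open balls.
\end{proof}

\section{Quasi-isometry}

In this section $d\geq2$ is fixed and $\T=\Tdk$. We prove the following theorem by showing that the coarse geometry of $\Sigma(k,M)$ depends neither on $M$ nor on $k$.

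\begin{theorem}\label{thm:qi}
Let $G\leq\Aut(\T_d)$ be admissible and let $k,k'\geq1$. Then $\AAut_G(\Tdk)$ is compactly generated and quasi-isometric to $V_{d,k'}$. In particular, the Neretin group $\AAut(\Tdk)$ is quasi-isometric to $V_{d,k'}$.
\end{theorem}

\subsection{Coding forests}

Let $D\subset\dT$ be the set of leftmost points of balls. The \emph{depth} of $x\in D$ is the least depth of a ball with leftmost point $x$. We enumerate $D$ so that the depth is non-decreasing, and order $D$ accordingly.

In a caret system over $\dT$, the \emph{leader} of a piece is the least point of $D$ in its support. The leader of $[B]$ is the leftmost point of $B$. We order the pieces of a forest by their leaders. Thus a piece has the same leader as its first child, and its other children have larger leaders. We define the \emph{height} of $[B]$ as minus the depth of $B$, and in general the height of a piece as one more than the height of its first child.

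Now let the system be $M$-regular. Fix a set $\Lambda$ of $M$ labels with $0\in\Lambda$. Label the parents of each $d$-forest bijectively by $\Lambda$, giving standard pieces the label $0$. Let $F$ be a vertex of the Stein graph and let $x\in D$. The descendants of pieces of $F$ that have leader $x$ form an infinite chain, in which each term is the first child of the previous one. Their heights are all the integers $j\leq H(x)$, for some $H(x)\in\ZZ$. For the term of height $j$, let $\lambda(x,j)$ be its label and let $E(x,j)$ be the set of leaders of its children other than the first. We call $(E(x,j),\lambda(x,j))$ the \emph{entry} at height $j$ in \emph{column} $x$.

For the standard forest of depth one we call these data the \emph{standard code}. There $-H(x)$ is the depth of $x$, all labels are $0$, and $E(x,j)$ consists of points of depth $1-j$.

\begin{definition}
A \emph{code} consists of integers $H(x)$ for $x\in D$ and entries $(E(x,j),\lambda(x,j))$ for $j\leq H(x)$, such that
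\begin{enumerate}
\item $\lambda(x,j)\in\Lambda$, and $E(x,j)$ is a set of $d-1$ points of $D$ that are larger than $x$;
\item the sets $E(x,j)$ are pairwise disjoint; and
\item all but finitely many of the integers and entries are those of the standard code.
\end{enumerate}
A \emph{root} of the code is a point of $D$ that lies in no $E(x,j)$.
\end{definition}

\begin{lemma}\label{lem:code}
The above construction is a bijection from the vertices of the Stein graph to the codes. The leaders of the pieces of a forest are the roots of its code. Splitting the piece with leader $x$ deletes the top entry of column $x$.
\end{lemma}

\begin{proof}
The last statement is clear, and since the graph is connected it implies the third property of a code. The first property is also clear. For $y\in D$, the largest descendant with leader $y$ is either a piece of the forest, or a child other than the first of exactly one descendant. This gives the second property and the statement about roots.

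Given a code, choose $n$ so large that deleting the finitely many entries of height greater than $-n$ leaves the code of the standard forest of depth $n$. Put these entries back one at a time, going through the columns in decreasing order and through each column from bottom to top. When the entry at $(x,j)$ is about to be restored, $x$ and the points of $E(x,j)$ are roots. So restoring it amounts to merging $d$ pieces into their parent with label $\lambda(x,j)$. This proves surjectivity.

If two forests have the same code, split both at the same leaders until both are standard. They are then equal, since a standard piece is determined by its leader and height. The merges undoing these splits are determined by the deleted entries. This proves injectivity.
\end{proof}

\subsection{Multiplying the number of parents}

\begin{proposition}\label{prop:multiply}
The spaces $\Sigma(k,M)$ and $\Sigma(k,2^{d-1}M)$ are quasi-isometric.
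\end{proposition}

\begin{proof}
Let $\St$ and $\St'$ be the two Stein graphs. We view their vertices as codes with labels in $\Lambda$ and $\Lambda\times\{0,1\}^{d-1}$ respectively. Let $\St^+$ be the graph whose vertices are the pairs $(C,\beta)$, where $C$ is a vertex of $\St$ and $\beta\colon D\to\{0,1\}$ has finite support. An edge either splits $C$ and keeps $\beta$, or keeps $C$ and \emph{flips} the value of $\beta$ at one root of $C$.

\emph{Step 1:} There is a bi-Lipschitz bijection $\Phi\colon\St^+\to\St$ that preserves the set of roots.

In column $x$, pair the sets $E(x,2i)$ and $E(x,2i-1)$ whenever $2i\leq H(x)$. The \emph{bit} of this pair is $0$ if $\min E(x,2i)<\min E(x,2i-1)$, and $1$ otherwise. All bits of the standard code are $0$, so every code has only finitely many non-zero bits. Interchanging the two sets of a pair changes its bit and no other, and yields a code with the same roots.

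Let $(b_1,b_2,\dots)$ be the bits in column $x$ of $C$, read from the top. Define $\Phi(C,\beta)$ by interchanging sets within pairs so that, for every $x$, this sequence becomes
\[
(\beta(x),b_1,b_2,\dots).
\]
This takes finitely many interchanges. Shifting the bits back up gives an inverse, so $\Phi$ is a bijection.

Both $\Phi$ and $\Phi^{-1}$ act column by column and preserve $H$. For $j\leq H(x)-3$, the new entry at $(x,j)$ depends only on the old entries at $(x,j')$ with $j'\leq j+3$. Two adjacent vertices differ only at one common root $x$, either by the top entry of the column or by the value $\beta(x)$. Hence their images become equal after at most four splits at $x$ in each, and at most one flip. So $\Phi$ and $\Phi^{-1}$ are $9$-Lipschitz.

\emph{Step 2:} The set of vertices of $\St^+$ with $k$ roots is quasi-isometric to $\Sigma(k,2^{d-1}M)$.

Define $\Psi\colon\St^+\to\St'$ by appending to each label $\lambda(x,j)$ the values of $\beta$ on the ordered set $E(x,j)$. This map is surjective and $1$-Lipschitz. It preserves the roots, and it forgets exactly the values of $\beta$ at the roots. Starting from any preimage, a split in $\St'$ lifts to a split, and a merge lifts to at most $d-1$ flips followed by a merge. So for vertices $u,v$ with $k$ roots we have
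\[
\dist(\Psi u,\Psi v)\leq\dist(u,v)\leq d\cdot\dist(\Psi u,\Psi v)+k.\qedhere
\]
\end{proof}

\begin{remark}
For $d=2$ and $M=1$, this already shows that $\AAut(\T_{2,k})$ is quasi-isometric to $V_{2,k}\cong V$.
\end{remark}

\subsection{Adding one parent}

The next lemma allows us to hand parents over from one $d$-forest to a nearby one, as long as the pieces that witness the nearness are not handed over themselves.

\begin{lemma}\label{lem:transport}
Let $(P,\pi)$ be a caret system over $\dT$ and let $A\subset P$ be a set of non-standard pieces. Let $\pi'$ be a map from $P$ to the $d$-forests that agrees with $\pi$ outside $A$. Assume that for every $p\in A$ the forests $\pi(p)$ and $\pi'(p)$ become equal after splitting, in each of them, one piece that is not in $A$. Then $(P,\pi')$ is a caret system, and the identity is a bi-Lipschitz map between the two Stein graphs.
\end{lemma}

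\begin{proof}
The first two axioms are clear. A split for either map is a composition of at most three splits and merges for the other. In particular, every forest is joined to a standard forest by splits and merges for $\pi'$. By Remark \ref{rem:confluence} the two have a common refinement for $\pi'$. It is standard, because it refines a standard forest. So the third axiom holds, and the identity is $3$-bi-Lipschitz.
\end{proof}

\begin{proposition}\label{prop:add}
For $M\geq21$ the spaces $\Sigma(k,M)$ and $\Sigma(k,M+1)$ are bi-Lipschitz equivalent.
\end{proposition}

\begin{proof}
We construct a caret system that Lemma \ref{lem:transport} turns into an $M$-regular one and also into an $(M+1)$-regular one. Its pieces will be coloured red or blue, with all standard pieces blue.

In such a coloured system, a \emph{hub} consists of a colour $c$ and a forest with $2d-1$ pieces $t_1,\dots,t_{d-1},u_1,\dots,u_d$, listed in order. We attach two kinds of $d$-forests to it.
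\begin{itemize}
\item Its \emph{consumers} are the forests $\{t_1,\dots,t_{d-1},p\}$, where $p$ is a parent of colour $c$ of $\{u_1,\dots,u_d\}$.
\item Its \emph{suppliers} are the forests $\{p',t_2,\dots,t_{d-1},u_i\}$, where $1\leq i\leq d$ and $p'$ is a non-standard parent of colour $c$ of $\{t_1\}\cup\{u_j\mid j\neq i\}$.
\end{itemize}
Here $p$ is the last piece of the consumer and $p'$ is the first piece of the supplier, and splitting this piece recovers the hub. So every $d$-forest is a consumer of exactly one hub and a supplier of at most one hub.

Let $\varphi$ be a function from the $d$-forests to $\{0,1,2\}$ that vanishes on those that are not suppliers. For a colour $c$ and a $d$-forest $\sigma$ put
\begin{align*}
\delta_c(\sigma):={}&(\varphi(\sigma)+1)\cdot\mathbf 1[\text{the last piece of $\sigma$ has colour $c$}]\\
&-\varphi(\sigma)\cdot\mathbf 1[\text{the first piece of $\sigma$ has colour $c$}].
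\end{align*}
Then $-2\leq\delta_c\leq3$ and $\delta_{\rm red}+\delta_{\rm blue}=1$. Let $b:=M-17\geq4$.

\emph{Step 1:} There are a coloured caret system and a function $\varphi$ as above such that
\begin{enumerate}
\item[(a)] every $d$-forest $\sigma$ has $b$ blue parents and $17+\delta_{\rm blue}(\sigma)$ red parents; and
\item[(b)] for every hub, the sum of $\varphi$ over its suppliers equals the sum of $\varphi+1$ over its consumers.
\end{enumerate}

We start with the standard pieces and put $\varphi=0$ on the $d$-forests of complexity $0$. Assume that the pieces of complexity at most $n$ have been constructed, that $\varphi$ is defined on the $d$-forests of complexity at most $n$, and that (a) and (b) hold for $d$-forests and hubs of complexity less than $n$. Give each $d-forest$ of complexity $n$ as many new parents of each colour as (a) demands. These are the pieces of complexity $n+1$. Put $\varphi=0$ on those $d$-forests of complexity $n+1$ that are not suppliers.

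The remaining $d$-forests of complexity $n+1$ are the suppliers of the hubs of complexity $n$. All consumers and suppliers of these hubs exist by now. We treat the hubs in increasing order of $\|t_1\|$. When a hub is reached, $\varphi$ is already defined on its consumers. Indeed, a consumer has complexity $n$ or $n+1$. If it has complexity $n+1$ and is a supplier, then $t_1$ is non-standard and the hub that it supplies begins with the first child of $t_1$. So that hub was treated earlier.

By (a), a red hub has at most $20$ consumers and at least $15d\geq30$ suppliers. A blue hub has $b$ consumers and at least $2(b-1)$ suppliers. A consumer asks for at most $3$ and a supplier can give up to $2$. Since $3\cdot20\leq2\cdot30$ and $3b\leq4(b-1)$, we can define $\varphi$ on the suppliers so that (b) holds. This completes the induction.

\emph{Step 2:} The system can be made $(M+1)$-regular.

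At every red hub, take $\varphi(\sigma)$ non-standard blue parents away from each supplier $\sigma$. Distribute them among the consumers of the hub, giving $\varphi(\sigma')+1$ to the consumer $\sigma'$. This is possible by (a) and (b). The pieces handed over are blue, while a supplier and a consumer of a red hub become equal after splitting one red piece in each. So Lemma \ref{lem:transport} applies. In the new system a $d$-forest $\sigma$ has
\[
b+\delta_{\rm red}(\sigma)+17+\delta_{\rm blue}(\sigma)=M+1
\]
parents.

\emph{Step 3:} The system can be made $M$-regular.

Return to the system of Step 1. At every blue hub, take $\varphi(\sigma')+1$ red parents away from each consumer $\sigma'$, and give $\varphi(\sigma)$ of them to each supplier $\sigma$. Lemma \ref{lem:transport} applies with the roles of the colours reversed. The number of red parents of a $d$-forest $\sigma$ changes by $-\delta_{\rm blue}(\sigma)$, so it ends up with $b+17=M$ parents.

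The three Stein graphs have the same vertices and bi-Lipschitz equivalent metrics. Lemma \ref{lem:unique} finishes the proof.
\end{proof}

\subsection{Changing the valency of the root}

\begin{proposition}\label{prop:root}
Let $M=(d-1)!$. Then $\Sigma(k,M)$ and $\Sigma(k',M)$ are coarsely equivalent for all $k,k'\geq1$.
\end{proposition}

\begin{proof}
Let $\xi$ be the least point of $D$. List the maximal balls $B_1,B_2,\dots$ of $\dT\setminus\{\xi\}$ by non-decreasing depth. There are $k-1$ of depth one and $d-1$ of every other depth. Call a piece \emph{special} if its support contains $\xi$. The other pieces form an $M$-regular caret system $Q$ over $Z=\bigsqcup_iB_i$. Let $\mathcal W$ be the set of sequences $w=(w_1,w_2,\dots)$ in $Q$ whose supports partition $Z$, and which satisfy $w_i=[B_{i+s}]$ for some $s\in\ZZ$ and all large $i$. Counting balls modulo $d-1$ shows that $d-1$ divides $s$.

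We call $w,w'\in\mathcal W$ \emph{$r$-close} if they become equal after deleting initial segments of lengths at most $r$, and the two deleted forests have a common refinement reached by at most $r$ splits from each. By Lemma \ref{lem:unique}, the set $\mathcal W$ with these relations does not depend on $k$. It therefore suffices to find a surjection $F\colon\mathcal W\to\Sigma(k,M)$ such that a bound on closeness gives a bound on the distance of the images, and conversely.

For a $d$-forest containing a special piece, identify its $M$ parents with the orderings of its other $d-1$ pieces. We do this so that standard parents correspond to the order of the $B_i$. Repeatedly splitting a special piece then produces an infinite \emph{list} of pieces of $Q$. The piece is determined by its list, because its special descendants are eventually standard.

Let $w\in\mathcal W$. For large $n\equiv k-1\pmod{d-1}$, the tail $(w_{n+1},w_{n+2},\dots)$ is the list of a standard special piece. Merging the earlier terms into it, $d-1$ at a time, we find a special piece $t$ with list $(w_k,w_{k+1},\dots)$. Put $F(w):=\{t,w_1,\dots,w_{k-1}\}$. This map is onto $\Sigma(k,M)$.

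Assume that $\dist(F(w),F(w'))\leq r$, and take a common refinement as in Remark \ref{rem:confluence}. The list of its special piece is a tail of both $w$ and $w'$, and its other pieces refine the two initial segments. So $w$ and $w'$ are $(k+dr)$-close.

Conversely, let $w$ and $w'$ be $r$-close. The lengths of the deleted segments are congruent modulo $d-1$. After extending both segments by the same terms, at most $k+d$ of them, both lengths have the form $k-1+m(d-1)$ with $m\geq0$. The common tail is then the list of one special piece, which appears in $F(w)$ and in $F(w')$ after at most $r+k+d$ splits. With at most $r$ further splits in each, the two forests become equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qi}]
Five applications of Proposition \ref{prop:multiply} replace any $M$ by a number larger than $21$. So by Proposition \ref{prop:add}, the coarse equivalence class of $\Sigma(k,M)$ does not depend on $M$. By Proposition \ref{prop:root} it does not depend on $k$ either. Lemma \ref{lem:model} now shows that $\AAut_G(\Tdk)$ is coarsely equivalent to $V_{d,k'}$, which is finitely generated \cite{h74}. Hence $\AAut_G(\Tdk)$ is compactly generated, and the coarse equivalence is a quasi-isometry.
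\end{proof}

Compact presentability and the Dehn function are quasi-isometry invariants \cite{ch16,lb17}, and so is type $F_\infty$ \cite{cc20}. With Brown's theorem we get the following. It recovers the finiteness results of \cite{lb17,st17} for these groups and turns Le Boudec's inequality into an equivalence.

\begin{corollary}
For admissible $G$, the group $\AAut_G(\Tdk)$ is compactly presented and of type $F_\infty$, and its Dehn function is equivalent to that of $V_{d,1}$.
\end{corollary}

\section{Measure equivalence}

In this section $G$ is either $\Aut(\T_d)$ or trivial, and $\Gamma=\AAut_G(\Tdk)$. The group $\Gamma$ is unimodular, since its dense subgroup $V_{d,k}$ has finite abelianization \cite{h74}. Measure equivalence is meant in the sense of Bader, Furman and Sauer \cite{bfs13}.

\begin{theorem}\label{thm:me}
For all $d\geq2$ and $k\geq1$, the groups $\AAut(\Tdk)$ and $V_{d,k}$ are measure equivalent to Thompson's group $V$.
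\end{theorem}

We rely on two known results. The first is due to Koivisto, Kyed and Raum, the second to Dudko and Medynets.

\begin{theorem}[\cite{kkr21}]\label{thm:kkr}
Two unimodular, locally compact, second countable groups are measure equivalent if and only if they have essentially free, ergodic, probability measure preserving actions whose cross section equivalence relations are stably orbit equivalent.
\end{theorem}

If $K$ is a compact open subgroup, then the relation induced by the action on the space of $K$-orbits is a cross section equivalence relation. Stable orbit equivalence means that the restrictions to some sets of positive measure are isomorphic after normalizing the measures.

\begin{theorem}[\cite{dm14}]\label{thm:dm}
Every non-trivial ergodic probability measure preserving action of $V$ is essentially free.
\end{theorem}

\subsection{Measured presentations}

Measure spaces are standard, $\sigma$-finite and without atoms, maps are Borel, and null sets are ignored. A map is a \emph{local isomorphism} if its domain is a countable union of sets on which it is injective and measure preserving.

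For a measure space $(\Omega,\mu)$, let $\F_n(\Omega):=\Omega^n/\Sym(n)$ with the image of the measure $\mu^n/n!$, and let $\F(\Omega):=\bigsqcup_{n\geq1}\F_n(\Omega)$. We write its elements as sums $t_1+\dots+t_n$. The quotient maps $\Omega^n\to\F_n(\Omega)$ and the addition $\F(\Omega)\times\F(\Omega)\to\F(\Omega)$ are local isomorphisms.

\begin{definition}
A \emph{presentation} on $\Omega$ is a local isomorphism $\pi\colon\Omega\to\F(\Omega)$. As before, replacing a summand $t$ by $\pi(t)$ is a \emph{split} and the inverse is a \emph{merge}. For $A\subset\Omega$ we denote by $\sim_A$ the equivalence relation on $\F(\Omega)$ generated by the splits of summands in $A$. We write $\sim$ for $\sim_\Omega$.
\end{definition}

These relations have countable classes and preserve the measure. Hence every Borel map whose graph lies in one of them is a local isomorphism, and equivalent elements with a given Borel property can be chosen in a Borel way. As in Remark \ref{rem:confluence}, two sums are equivalent if and only if they have a common refinement.

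\begin{lemma}\label{lem:tietze}
Let $\pi$ be a presentation on $\Omega$.
\begin{enumerate}
\item \emph{(Replacement.)} Let $A_0\subset A_1\subset\dots$ have union $\Omega$. Let $\pi'\colon\Omega\to\F(\Omega)$ agree with $\pi$ on $A_0$ and satisfy $\pi'(t)\sim_{A_n}\pi(t)$ for all $n$ and all $t\in A_{n+1}$. Then $\pi'$ is a presentation with the same relation $\sim$.
\item \emph{(Elimination.)} Let $\Omega'\subset\Omega$. Assume that splitting summands outside $\Omega'$ turns almost every $F$ into an element $r(F)\in\F(\Omega')$ in finitely many steps. Then $r\circ\pi$ is a presentation on $\Omega'$, and its relation is the restriction of $\sim$.
\end{enumerate}
\end{lemma}

\begin{proof}
The new maps are local isomorphisms, since their values are equivalent to those of $\pi$. In the first part, $\pi$ and $\pi'$ define the same relation $\sim_{A_n}$ by induction on $n$. In the second part, $r$ is additive and is the identity on $\F(\Omega')$. It sends a split of $t\in\Omega'$ to a split for $r\circ\pi$, and any other split to an equality. Conversely, a split for $r\circ\pi$ is a sequence of splits for $\pi$.
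\end{proof}

We also need the following standard consequence of ergodicity.

\begin{lemma}\label{lem:match}
Let $R$ be an ergodic measure preserving equivalence relation with countable classes on a space $Z$. For $i=1,2$ let $f_i\colon Z_i\to Z$ be local isomorphisms, where $Z_1$ and $Z_2$ have the same finite measure. Then there is an isomorphism $\theta\colon Z_1\to Z_2$ such that $f_2(\theta z)$ is $R$-equivalent to $f_1(z)$ for almost every $z$.
\end{lemma}

\begin{proof}
Take a partial isomorphism with this property that is maximal up to null sets. The complements of its domain and range have the same measure. If this measure is positive, choose in each a set of positive measure on which $f_i$ is injective. By ergodicity, some partial isomorphism with graph in $R$ joins subsets of positive measure of the two images. It extends $\theta$, which is a contradiction.
\end{proof}

We will pass from $\Gamma$ to $V$ through presentations of the following kind.

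\begin{definition}
Let $q\geq1$, and let $L$ be a probability space of \emph{letters} with a uniformly distributed \emph{class} map $c\colon L\to\ZZ/q$. Let $Y:=L^{\NN}\times\ZZ/q$ carry a positive multiple of the product probability measure. The class of an element of $Y$ is its last coordinate, and the class of a sum is the sum of the classes. A \emph{stack presentation} is a presentation on $Y\sqcup L$ of the form
\[
(\ell_1,\ell_2,\dots;i)\mapsto\ell_1+(\ell_2,\ell_3,\dots;i-c(\ell_1)),\qquad \ell\mapsto\rho(\ell),
\]
where $\rho\colon L\to\F(Y)$ is a local isomorphism that preserves classes.
\end{definition}

\begin{lemma}\label{lem:ergodic}
In a stack presentation, for all $n$ and $i$, the restriction of $\sim_Y$ to the elements of class $i$ in $\F_n(Y)$ is ergodic.
\end{lemma}

\begin{proof}
Splitting off finitely many letters of a summand and merging them back in another order realizes any finitary permutation of its letters. By the Hewitt--Savage zero-one law, an invariant function depends only on the classes of the $n$ summands. Moving a letter from one summand to another shows that it depends only on their sum.
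\end{proof}

\subsection{From almost automorphisms to stacks}

\begin{proposition}\label{prop:tostack}
For every small enough $\varepsilon>0$ there are an essentially free probability measure preserving action of $\Gamma$ and a stack presentation on $X\sqcup W$, with $q=1$ and with $X=W^{\NN}$ of measure $\varepsilon$, such that:
\begin{enumerate}
\item the relation $\sim$ on $\F_k(X)$ is, up to scaling the measure, the restriction of a cross section equivalence relation to a set of positive measure; and
\item almost every element of $\F_{d(d-1)+1}(X)$ is equivalent to an element of $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1:} We construct the action.

We colour vertices red, blue or white according to the following rule. If a vertex has exactly one child that is not white, then it has the colour of that child. Otherwise it is white. Let $\omega:=d^{-1/(d-1)}$ and $0<\alpha<1-\omega$. Suppose that the children of a vertex are independently red, blue and white with probabilities $\alpha$, $1-\omega-\alpha$ and $\omega$. Since $d\omega^{d-1}=1$, the colour of the vertex has the same law. So there is a random colouring of $\T_d$ that obeys the rule and has independent colours with this law on every level. It is a recursive tree process in the sense of \cite{ab05}.

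Colour $\Tdk$, without its root, by $k$ independent copies of this colouring. For every partition of $\partial\Tdk$ into balls, the colourings of the corresponding subtrees are again independent copies of it. An element of $\Gamma$ acts by transporting the colours outside a large finite subtree and recomputing the other colours by the rule. This action preserves the measure.

Let $\Omega$ be the space of colourings of $\T_d$ modulo $G$. We call its elements \emph{trees}, and the colour of a tree is that of its root. Scale the law on $\Omega$ to have total mass $(d!)^{1/(d-1)}$ if $G=\Aut(\T_d)$, and mass $1$ if $G$ is trivial. Let $\pi\colon\Omega\to\F_d(\Omega)$ send a tree to the sum of its $d$ maximal proper subtrees. In the first case $\pi$ is a measure preserving bijection. In the second case it is the quotient map $\Omega\cong\Omega^d\to\F_d(\Omega)$.

Let $X$ be the set of red trees and $U$ the set of white trees. Choose $\alpha$ so that $X$ has measure $\varepsilon$. A red tree consists of its red child and an element of $W$, where $W:=\F_{d-1}(U)$ in the first case and $W:=U^{d-1}\times\{1,\dots,d\}$, with counting measure on the last factor, in the second. In both cases $W$ has mass $d\omega^{d-1}=1$, and $X\cong W\times X$ preserves the measure. Iterating gives a sequence in $W$ that determines the tree. So $X\cong W^{\NN}$, with $\varepsilon$ times the product measure.

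The space $W$ is not a single atom, so $X$ has no atoms. Almost every tree has a red vertex, and the subtrees of an atom are atoms. Hence $\Omega$ has no atoms, and $\pi$ is a presentation. It also follows that almost surely, subtrees at incomparable vertices define different elements of $\Omega$. Every non-trivial element of $\Gamma$ maps some ball $B$ to a disjoint ball $B'$ by a map in $J_{B'}GJ_B^{-1}$. So the action is essentially free.

The space of orbits of the compact open subgroup $G\wr\Sym(k)$ is $\F_k(\Omega)$. Two of its points come from the same $\Gamma$-orbit exactly when they have a common refinement. So the restriction of $\sim$ to $\F_k(\Omega)$ is a cross section equivalence relation. Moreover, $d(d-1)+1$ red trees can be merged into $d-1$ white trees and a red one, and these into a single red tree. It remains to show that on $\F(X)$ the relation $\sim$ comes from a stack presentation.

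\emph{Step 2:} Let $U_0\subset U$ be the set of trees without white children and put $A_0:=X\cup U_0$. Almost every sum with a red summand is $\sim_{A_0}$-equivalent to an element of $\F(X)$.

Repeatedly splitting the red summand almost surely releases infinitely many white trees with only red children. By splitting enough of these, we get as many red summands as we like without creating blue ones. Merge each blue summand with $d-1$ red ones into a tree in $U_0$. Then merge $d$ red summands into a tree in $U_0$, at most $d-2$ times, so that the number of white summands becomes divisible by $d-1$. Finally merge the white summands, $d-1$ at a time, with a remaining red one.

\emph{Step 3:} We eliminate the trees that are not red.

Let $A_n$ be the union of $U_0$ and the set of trees with a red vertex at distance at most $n$ from the root. These sets exhaust $\Omega$. If $t\in A_{n+1}\setminus A_n$, then a red summand appears in $\pi(t)$ after splitting elements of $A_n$. By Step 2 there is a $\pi'(t)\in\F(X)$ with $\pi'(t)\sim_{A_n}\pi(t)$. Put $\pi':=\pi$ on $A_0$, and replace $\pi$ by $\pi'$ using Lemma \ref{lem:tietze}.

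Now every tree outside $X$ becomes a sum of red trees after two rounds of splits, so we can eliminate $\Omega\setminus X$. The resulting presentation on $X\cong W\times X$ has the form $(w,x)\mapsto\rho(w)+x$ for a local isomorphism $\rho\colon W\to\F(X)$. The same presentation results from the stack presentation defined by $\rho$ if we eliminate $W$.
\end{proof}

\subsection{From stacks to Thompson's group}

An isomorphism of probability spaces $Y\to Y\times Y$, $y\mapsto(y_1,y_2)$, defines a presentation $y\mapsto y_1+y_2$, which we call \emph{binary}. It also defines a measure preserving action of $V$ on $Y$. Namely, the element given by a tree pair splits $y$ along the first tree, permutes the results, and merges them along the second tree. Two points of $Y$ lie in the same orbit exactly when they have a common refinement. So the orbit relation is the restriction of $\sim$ to $Y$.

\begin{proposition}\label{prop:toV}
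Consider a stack presentation on $X\sqcup W$ with trivial classes, given by $\rho\colon W\to\F(X)$, where $X$ has measure $\varepsilon$. Let $q$ be the greatest common divisor of the numbers $n$ for which $\rho^{-1}(\F_n(X))$ has positive measure. Assume that $q\varepsilon\leq1$.

Then $X$ embeds in a probability space $Y$ with a binary presentation that induces the same relation on $\F(X)$. There is an additive $\sim$-invariant class map $\F(Y)\to\ZZ/q$ such that $X$ has class $1$ and $V$ acts ergodically on the set $Y_i$ of points of class $i$, for every $i$.
\end{proposition}

\begin{proof}
\emph{Step 1:} We cut the letters of $W$ into smaller letters, which enlarges $X$ to a probability space.

Let $L:=\ZZ/q\times[0,1]$ with the uniform probability measure, the class being the first coordinate. Call a letter \emph{marked} if its second coordinate is at most $q\varepsilon$. Let $Y:=L^{\NN}\times\ZZ/q$ with the product probability measure. Let $\widetilde X\subset Y$ be the set of elements of class $1$ whose first letter is marked. It has measure $\varepsilon$.

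Splitting off the first letter preserves the measure on $Y$, so almost every point of $\widetilde X$ returns to $\widetilde X$. The letters split off until the first return form a word $\ell_1\cdots\ell_n$ with three properties: $\ell_1$ is marked, the word has class $0$, and there is no $1\leq j<n$ such that $\ell_1\cdots\ell_j$ has class $0$ and $\ell_{j+1}$ is marked. Let $\widetilde W\subset\bigsqcup_nL^n$ be the set of all such words. Concatenation is an isomorphism $\widetilde W\times\widetilde X\to\widetilde X$. Hence $\widetilde W$ has mass $1$, and $\widetilde X\cong\widetilde W^{\NN}$ with $\varepsilon$ times the product measure. The words of length one have mass $\varepsilon$.

Choose $W_0\subset W$ of measure $\varepsilon/2$ such that the numbers $s$ for which $W_0\cap\rho^{-1}(\F_s(X))$ has positive measure still have greatest common divisor $q$. The relation $\sim_{X\cup W_0}$ is ergodic on
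\[
Z:=\bigsqcup_{q\mid n}\F_n(X).
\]
Indeed, it is ergodic on each $\F_n(X)$ by Lemma \ref{lem:ergodic}. Splitting off a letter in $W_0$ and then splitting that letter connects $\F_n(X)$ to $\F_{n+s}(X)$, for each of these numbers $s$.

Choose a measure preserving embedding $\theta$ of $W_0$ into the words of length one, and put $\rho'(\theta w):=\rho(w)$. On the remaining letters of class $i$, let $\rho'$ be any local isomorphism into $\F_n(X)$, where $n\in\{1,\dots,q\}$ represents $i$. Summing over the letters of a word extends $\rho'$ to a local isomorphism $\widetilde W\to Z$. Apply Lemma \ref{lem:match} to $\rho$ on $W\setminus W_0$ and $\rho'$ on $\widetilde W\setminus\theta(W_0)$. It extends $\theta$ to an isomorphism $W\to\widetilde W$ with $\rho'(\theta w)\sim_{X\cup W_0}\rho(w)$. By Lemma \ref{lem:tietze} we may replace $\rho$ by $\rho'\circ\theta$.

We now identify $W$ with $\widetilde W$ and $X$ with $\widetilde X$ by means of $\theta$. Then $\rho'\colon L\to\F(X)\subset\F(Y)$ preserves classes, so it defines a stack presentation on $Y\sqcup L$. Eliminating $L$ and $Y\setminus X$ from it gives the presentation $(w,x)\mapsto\rho'(w)+x$ on $X$. So does eliminating $W$ from the presentation on $X\sqcup W$. Hence the two stack presentations induce the same relation on $\F(X)$.

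\emph{Step 2:} We replace $\rho'$ by an isomorphism $L\to Y$.

The set $L_0$ of letters $\ell$ for which $\rho'(\ell)$ has a single summand has positive measure. Let $n\geq2$. Among the elements of $\F_n(Y)$ of any given class, those with a summand in $\rho'(L_0)$ have positive measure. Such a summand can be turned into a letter and merged with another summand. So by Lemma \ref{lem:ergodic}, almost every element of $\F_n(Y)$ is $\sim_{Y\cup L_0}$-equivalent to an element of $\F_{n-1}(Y)$, and hence to an element of $Y$. By replacement we may assume that $\rho'$ takes values in $Y$.

The set $L_i$ of letters of class $i$ and the set $Y_i$ both have measure $1/q$, and $\sim_Y$ is ergodic on $Y_i$. Apply Lemma \ref{lem:match} to $\rho'\colon L_i\to Y_i$ and the identity of $Y_i$, for every $i$. We get a class preserving isomorphism $\rho''\colon L\to Y$ with $\rho''(\ell)\sim_Y\rho'(\ell)$. Replace $\rho'$ by $\rho''$ and eliminate $L$. What remains is the binary presentation given by $Y\cong L\times Y\cong Y\times Y$. Its relation preserves classes, and it is ergodic on each $Y_i$ by Lemma \ref{lem:ergodic}.
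\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:me}]
Apply Proposition \ref{prop:tostack} with $\varepsilon\leq1/(d(d-1))$, and let $q$ be as in Proposition \ref{prop:toV}. Equivalent elements of $\F(X)$ have the same number of summands modulo $q$. So $q$ divides $d(d-1)$, and Proposition \ref{prop:toV} applies. The action of $V$ on $Y_k$, where $k$ is read modulo $q$, is ergodic on a space without atoms. By Theorem \ref{thm:dm} it is essentially free.

By Lemma \ref{lem:ergodic} the relation $\sim$ is ergodic on $\F_k(X)$. Hence $\Gamma$ acts ergodically and essentially freely on the set of colourings whose orbits meet the preimage of $\F_k(X)$, and this set has positive measure. Merging the $k$ summands into one, in a Borel way, gives a local isomorphism $\F_k(X)\to Y_k$ whose graph lies in $\sim$. On a set of positive measure it is injective. There it is an isomorphism between restrictions of the cross section equivalence relation of $\Gamma$ and of the orbit relation of $V$. Theorem \ref{thm:kkr} completes the proof.
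\end{proof}

\end{document}
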